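# A finiteness theorem for the Chow group of zero-cycles of a family of linear algebraic groups over a number field

Claude

*Autonomous unpublished manuscript*

**Summary.** *Let $X\to Y$ be a morphism of smooth projective varieties over a number field or a $p$-adic field, with generic fibre birational to a connected linear group. We show that $CH_0(X)\to CH_0(Y)$ has finite kernel. The base is arbitrary and no prime is excluded.*

Let $k$ be a field of characteristic zero and $\varphi:X\to Y$ a dominant morphism of smooth, projective, connected $k$-varieties. We write $A_0(X/Y)$ for the kernel of $\varphi_*:CH_0(X)\to CH_0(Y)$. For $Y=\operatorname{Spec}k$ this is the group $A_0(X)$ of classes of degree zero.

Colliot-Thélène [CT05] proved that if $k$ is $p$-adic and $X$ compactifies a connected linear group, then $A_0(X)$ is finite up to $p$-primary torsion. He left open both the $p$-primary part and the case of number fields. We treat these questions for a group which varies, and may degenerate, over an arbitrary base.

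**Theorem.** *Let $k$ be a number field or a $p$-adic field. Let $\varphi:X\to Y$ be a dominant morphism of smooth, projective, connected $k$-varieties whose generic fibre is birational to a connected linear algebraic group over $k(Y)$. Then $A_0(X/Y)$ is finite.*

Nothing is assumed about $CH_0(Y)$. Over a number field, it follows that $CH_0(X)$ is finitely generated if and only if $CH_0(Y)$ is.

In §1 we reduce to families of tori. In §2 we prove a norm formula for tori over a $p$-adic field, which controls wild ramification. In §3 we show that points of bounded ramification index generate a finite subgroup of $CH_0/n$. The theorem is proved over $p$-adic fields in §4 and over number fields in §5. Section 6 gives a corollary and recalls earlier work.

## §1. Reduction to families of tori

The group $CH_0$ of a smooth projective variety is generated by the closed points of any dense open set, and is a stable birational invariant (see [CT05], §3). A rational map therefore induces a homomorphism on $CH_0$, computed in the obvious way where the map is defined. For $F/k$ finite and $x\in X(F)$, we write $[x]$ for the direct image of $\operatorname{Spec}F$.

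Let $G$ be a connected linear group over $K=k(Y)$. The group $A_0(X/Y)$ depends only on $G$, and we denote it by $A(G)$. Spread $G$ out over a dense open $U\subset Y$, and keep the letter $G$ for the total space, which we may take open in $X$. The unit section splits $\varphi_*$. So $A(G)$ is a direct summand of $CH_0(X)$, generated by the classes
$$\langle x\rangle=[x]-[1_{\varphi(x)}],\qquad x\in G(F),\ F/k\text{ finite}.$$
It vanishes if $G$ is $K$-rational.

**Lemma 1.** *(i) If $[K':K]=m$, the cokernel of $A(G_{K'})\to A(G)$ is killed by $m$.*

*(ii) There is a torus $T$ over a finitely generated extension of $K$ such that $A(G)$ is a quotient of $A(T)$.*

*Proof.* For (i), pull back and push forward. For (ii), the unipotent radical only contributes an affine space, so assume $G$ reductive. Let $T$ be the tautological torus over the variety of maximal tori of $G$. Its total space maps birationally to $G$, compatibly with unit sections. ∎

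From now on $T$ is a $K$-torus, split by a Galois extension with group $\Gamma$ of order $n$. Then $nA(T)=0$, so $A(T)$ is a direct summand of $CH_0(X)/n$. Choose a flasque resolution [CTSa77]
$$1\to S\to P\xrightarrow{\,q\,}T\to1$$
split by the same extension, with $P$ quasi-trivial. Spread it out over $U$, so that it is split by an étale $\Gamma$-cover $V\to U$.

For $y\in U(F)$, the map $\partial:T_y(F)\to H^1(F,S_y)$ is onto, and $\langle x\rangle$ depends only on $y$ and $\partial x$. Call a zero-cycle on $T$ *neutral* if it is the image of a zero-cycle on $P$. Since $A(P)=0$,
$$A(T)\simeq CH_0(X)/\{\text{neutral cycles}\}.\tag{1}$$

Let $F$ be a local field and $S$ an $F$-torus split by $E/F$, with Galois group $D$. By Tate–Nakayama duality, $H^1(F,S)$ is dual to $H^1(F,\hat S)=H^1(D,\hat S)$, and restriction is dual to corestriction. Hence, for $F'/F$ finite:

(2) the corestriction $H^1(F',S)\to H^1(F,S)$ is bijective if $F'$ is linearly disjoint from $E$;

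(3) the restriction $H^1(F,S)\to H^1(F',S)$ is zero if $|D|$ divides $[F':F]$.

For (3), note that $H^1(F',\hat S)$ comes from $F'\cap E$ and is killed by $[F':F'\cap E]$.

## §2. A norm formula for tori over a $p$-adic field

In this section $F$ is a $p$-adic field and $T$ is a single $F$-torus, whose minimal splitting field $E$ has a $p$-group $D$ as Galois group. We take $S$ and $P$ split by $E$. Let $\bar T$ be a smooth compactification of $T$.

Zero-cycles on $T_L$ are the Galois invariants of the group ring $\mathbf Z[T(\bar F)]$. This makes $CH_0(\bar T_L)$ a ring. Besides the trace $\operatorname{Tr}_{L/F}$, there is the multiplicative map $\mathcal N_{L/F}$ which sends a cycle to the product of its conjugates. It respects rational equivalence, being the Weil transfer of [Ka00] followed by the norm $R_{L/F}T\to T$. Here, for $x\in T(L)$, we regard $\langle x\rangle=[x]-[1]$ as a class on $\bar T_L$.

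**Proposition 2.** *For $L/F$ finite and $x\in T(L)$, one has $\operatorname{Tr}_{L/F}\langle x\rangle=\langle N_{L/F}\,x\rangle$.*

Call a finite extension $F'/F$ *admissible* if it is linearly disjoint from $E$ and the residue degree of $EF'/E$ is prime to $p$. If $\xi$ is a rational map from a curve to $T$, we extend $\xi$ by norms to the divisors supported in its domain.

**Lemma 3.** *There are a smooth projective $F$-curve $C$, possibly disconnected, and a rational map $\xi:C\dashrightarrow T$ such that, for every admissible $F'$, every class in $H^1(F',S)$ is $\partial\xi(\Delta)$ for some divisor $\Delta$ on $C_{F'}$.*

*Proof.* As $S$ is flasque, the torsor $\partial\xi$ extends to $C$, and $\partial\xi(\Delta)$ depends only on the linear equivalence class of $\Delta$ ([CTSa77], Props. 9 and 12). By Lichtenbaum [Li69], a nonzero element of $\operatorname{Br}(C_{F'})$ is nonzero on some divisor. So it suffices, for each nonzero $\lambda\in H^1(D,\hat S)$, to find a curve on which $\partial\xi\cup\lambda$ stays nonzero over every admissible $F'$.

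Let $D$ act diagonally on $\operatorname{Spec}O_E[\hat T]$, and let $\mathcal T$ be the open set where the action is free. It meets the special fibre. Put $\mathcal W=\mathcal T/D$. This scheme is regular, its reduced special fibre is regular, and its generic fibre is open in $T$. Twisting by the $D$-torsor $\mathcal T\to\mathcal W$ extends $S$, $P$, $T$ and the tautological section of $T$ over $\mathcal W$. Applying $\partial$ and cupping with $\lambda$ gives $\alpha\in H^2(\mathcal W,\mathbf G_m)$.

Let $\kappa\subset\kappa_E$ be the residue fields of $F$ and $E$. The maximal pro-$p$ Galois group of $\kappa((\tau))$ is free of infinite rank. So $\kappa((\tau))$ has a Galois extension with group $D$ containing $\kappa_E$ equivariantly. By local duality, the corresponding twisted torus has a point $t$ with $\partial t\cup\lambda\ne0$. Moving $t$ slightly, we make it algebraic over $\kappa(\tau)$ and put it in the free locus. Its image is a point $\zeta$ of the special fibre of $\mathcal W$ with $\alpha(\zeta)\neq0$. The residue field of $\zeta$ then has transcendence degree exactly one.

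Complete an equation of the reduced special fibre to a regular system of parameters at $\zeta$, and divide $\mathcal O_{\mathcal W,\zeta}$ by the other parameters. We obtain a discrete valuation ring $\mathcal O$ whose fraction field is the function field of a curve $C$ in $T$. Let $\tilde{\mathcal O}$ be its étale $D$-cover. The radical of $\tilde{\mathcal O}$ is generated by a uniformizer of $E$.

For admissible $F'$, the ring $\tilde{\mathcal O}\otimes_{O_E}O_{EF'}$ is therefore regular, with radical generated by a uniformizer of $EF'$, and $D$ acts freely on it. Its invariants form a regular semilocal ring with total ring of fractions $F(C)\otimes_FF'$. The degrees of its residue fields over that of $\zeta$ add up to the residue degree of $EF'/E$. One of them is prime to $p$, so $\alpha$ is nonzero there. Hence $\alpha$ is nonzero over $F(C)\otimes_FF'$. ∎

**Lemma 4.** *There is an integer $g$ with the following property. Let $F\subset F_1\subset F'$, with $F'$ admissible and Galois over $F_1$. For $x\in T(F_1)$, the class $\langle x\rangle$ is a sum of classes $\operatorname{Tr}_{M/F_1}\langle x'\rangle$, where $x'\in T(M)$ and both $[MF':M]$ and $[MF':F']$ are at most $g$.*

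*Proof.* On each component of $C$, choose a closed point in the domain of $\xi$ whose residue field contains $E$. Let $O$ be their union. By Riemann–Roch there is an integer $g_0$ such that, over any finite extension, every divisor is equivalent to a *small* divisor plus a divisor supported on $O$. Here small means effective, reduced, of degree at most $g_0$, and in the domain of $\xi$.

By (2) and Lemma 3, there is a small $\Delta'$ on $C_{F'}$ whose norm $\Delta$ to $C_{F_1}$ satisfies $\partial\xi(\Delta)=\partial x$. Let $\Delta_0$ be a small divisor equivalent to $\Delta$ modulo $O$. Then $[\xi(\Delta_0)]=[x]$.

For an effective divisor with geometric points $c_i$, put
$$\Lambda=\prod_i\bigl(1+t[\xi(c_i)]\bigr)\in CH_0(\bar T_{F_1})[t].$$
This polynomial is multiplicative in the divisor. It is constant in a linear system, since its coefficients then move in a rational family. For a point of $O$ it is a power of $1+t$, since $T$ splits over the residue field. Thus $\Lambda(\Delta_0)=\Lambda(\Delta)(1+t)^a$ for some $a\in\mathbf Z$.

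The top coefficient of $\Lambda(\Delta_0)$ is $[x]$. So $[x]$ is an integral combination of the coefficients of $\Lambda(\Delta)$ of index at most $g_0$. Apart from the constant term, these are sums of traces of points defined over fields $M$. Each $M$ is the field of definition of a nonempty set of at most $g_0$ geometric points of the $F_1$-scheme $\Delta'$. Hence $[MF':M]\le g_0$ and $[MF':F']\le g_0^{g_0}$. Now subtract degrees. The coefficients may be taken positive, as all the classes are torsion. ∎

*Proof of Proposition 2.* Classes of degree zero are killed by $|D|$, so we may make base extensions of degree prime to $p$.

*(a) One has $\langle x\rangle\langle x'\rangle=0$ for $x,x'\in T(F)$.* Fix $r$ large. Over an unramified $F_1/F$ of large degree prime to $p$, there are $r$ characters of order $p$ which are independent modulo those that become unramified over $EF_1$. They define an admissible $F'$ of degree $p^r$ over $F_1$. The fields $M$ of Lemma 4 then have degree over $F_1$ divisible by $|D|$. By (3), $\langle x'\rangle$ vanishes over each $M$, and the projection formula gives (a). The same holds over every finite extension of $F$.

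*(b) If $L/F$ is cyclic of degree $p$ and $x\in T(L)$, then $\mathcal N_{L/F}\langle x\rangle=0$.* Let $\sigma$ lift a generator of $\operatorname{Gal}(L/F)$. Take $g$ from Lemma 4 for $T_L$, and fix $r$ with $p^r\ge g^3|D|$.

Extend $F$ and $L$ by an unramified extension of large degree prime to $p$, and put $m=[F:\mathbf Q_p]$. The space $H^1(L,\mathbf Z/p)$ has dimension greater than $pm$, while its $\sigma$-invariants have dimension at most $m+2$. The subspace $H_0$ of classes which become unramified over $EL$ has bounded dimension. So $\sigma$ has at least $r$ Jordan blocks of size at least $2$ on the quotient by $H_0$. Choose $\chi_1,\dots,\chi_r$ such that the $\chi_i$ and the $\sigma\chi_i$ are independent modulo $H_0$. They define an admissible $L'$ with
$$[L':L]=p^r,\qquad [L'\cdot\sigma L':L]=p^{2r}.$$

By Lemma 4, $\langle x\rangle$ is the class of $\sum_{\omega\in\Omega}\langle x_\omega\rangle$ for a finite Galois set $\Omega$ over $L$, whose stabilizer fields $M_\omega$ satisfy the bounds of that lemma with respect to $L'$. Expand the norm as a sum of products $\prod_{j=0}^{p-1}\sigma^j\langle x_{\omega_j}\rangle$, and group the terms into Galois orbits over $F$.

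An orbit whose stabilizer fixes $L$ gives the trace of a product, which is zero by (a). Any other orbit gives $\operatorname{Tr}_{F_2/F}\,\mathcal N_{LF_2/F_2}\langle x_{\omega_0}\rangle$, where $LF_2$ contains $M_{\omega_0}$ and $\sigma M_{\omega_1}$. The $p$-part of $[LF_2:L]$ is at least $p^{2r}/g^2$, and that of $[M_{\omega_0}:L]$ is at most $p^rg$. So $|D|$ divides $[LF_2:M_{\omega_0}]$. By (3), $\langle x_{\omega_0}\rangle$ vanishes over $LF_2$. This proves (b).

For $L/F$ cyclic of degree $p$, expand $[N_{L/F}x]=\mathcal N_{L/F}([1]+\langle x\rangle)$ and apply (a) and (b). In general, after an extension of degree prime to $p$, the algebra $L$ is a product of towers of such extensions. The formula passes to towers, and passes to products because $x\mapsto\langle x\rangle$ is additive by (a). ∎

## §3. Points of bounded ramification

Analytic spaces are taken in the sense of Berkovich. Fix $r_n>0$ such that the series $(1+t)^{1/n}$ converges for $|t|\le r_n$.

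**Lemma 5.** *Let $C$ be a smooth projective curve and $Z$ a smooth projective variety over a $p$-adic field $F$. Let $\mathcal U\subset C^{\rm an}$ be a strictly affinoid domain, and $\gamma$ an analytic map from $\mathcal U$ to an affine open subset of $Z$. If $f\in F(C)^*$ satisfies $|f-1|<r_n$ on the boundary of $\mathcal U$, then $\gamma_*(\operatorname{div}f|_{\mathcal U})\in nCH_0(Z)$.*

*Proof.* Near the boundary, $f=h^n$ for an analytic unit $h$. Use $h$ to glue the trivial line bundles on a neighbourhood of $\mathcal U$ and on $C^{\rm an}\setminus\mathcal U$. By GAGA, $\operatorname{div}f|_{\mathcal U}\in n\operatorname{Pic}C$. This settles the case where $\gamma$ comes from a morphism $C\to Z$.

In general, $\mathcal O(\mathcal U)=\hat A[1/p]$ for an affine open $\operatorname{Spec}A$ of a model of $C$. Apply Artin approximation to the henselization of $(A,p)$ ([St], Tag 0AH5). It replaces $\gamma$, without changing its values on $\operatorname{div}f$, by a map defined on an étale neighbourhood of $\operatorname{Spec}A/p$. Then $\mathcal U$ is an affinoid domain of another curve, on which the new map is algebraic. ∎

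We shall use Deligne's finiteness theorem ([EK12], Thm. 8.1). Let $Z$ be smooth and connected over a finite field. Let $H$ be an effective Cartier divisor on a normal compactification, with support the complement of $Z$. On the normalization of each curve in $Z$, take the divisors of the functions congruent to $1$ modulo the pull-back of $H$. Then the quotient of $Z_0(Z)$ by these divisors is finitely generated.

**Proposition 6.** *Let $X$ be a smooth projective variety over a $p$-adic field $k$, and let $e,n\ge1$. The closed points of ramification index $e$ over $k$ generate a finite subgroup of $CH_0(X)/n$.*

*Proof.* Such a point defines an unramified point of $\operatorname{Sym}^eX$, in the locus of reduced cycles. Replacing $X$ by a desingularization of $\operatorname{Sym}^eX$, we may assume $e=1$.

Let $O,\pi,\kappa$ be the ring of integers, a uniformizer and the residue field of $k$. By smoothening ([BLR90], 3.1), all unramified points extend to a smooth $O$-model of finite type. So it suffices to treat the unramified integral points of a chart
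$$\mathcal Z=\operatorname{Spec}O[u,y,J^{-1}]/(Q),\qquad u=(u_1,\dots,u_d),\qquad \partial Q/\partial y\ \text{divides}\ J.$$

Two such points which are congruent modulo $\pi^N$ are the images of $0$ and $\pi^{N-1}$ under an analytic map from the closed unit disc. Take $N$ with $|\pi|^{N-1}<r_n$. Lemma 5, with $f=1-\pi^{N-1}/t$, shows that the two points have the same class.

Substitute $u=\sum_{i<N}\pi^i(u^{(i)})^{p^N}$, with new variables $u^{(i)}$. This gives a scheme of the same form, which we again call $\mathcal Z$. Its unramified points reach all the previous ones modulo $\pi^N$, and the class of the image of such a point in $X$ depends only on its reduction modulo $\pi$. We obtain a homomorphism
$$\phi:Z_0(\mathcal Z_\kappa)\to CH_0(X)/n,$$
and must show that its image is finite. Let $H$ be the hyperplane at infinity for the coordinates $(u,y,J^{-1})$. We show that $\phi$ kills Deligne's relations for a fixed multiple $\mu H$.

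Let $\bar C$ be the complete normalization of a curve in $\mathcal Z_\kappa$. Lift it to a smooth projective $O$-curve, with generic fibre $C$. Lift its closed points to étale $O$-schemes, and divisors accordingly. Choose a reduced effective divisor $\Sigma$ of large degree at finite distance, and put $\Theta=H|_{\bar C}+\Sigma$. Then $u,y,J^{-1}$ lift to sections $\tilde u,\tilde y,\tilde\jmath$ of $\mathcal O(\Theta)$.

Let $\vartheta:C^{\rm an}\to[0,1]$ be the absolute value of a local equation of $\Theta$. The lifts are bounded by $\vartheta^{-1}$, and
$$|Q(\tilde u,\tilde y)|\le|\pi|\vartheta^{-c},\qquad |J(\tilde u,\tilde y)\,\tilde\jmath-1|\le|\pi|\vartheta^{-c}.$$
Newton's method corrects $\tilde y$ to give an analytic map to $\mathcal Z_k$ on $\mathcal U=\{\vartheta^{c'}\ge|\pi|\}$, with the given reduction where $\vartheta=1$. The constants $c$ and $c'$ depend only on $Q$ and $J$. Choose $\mu$ with $|\pi|^{\mu/c'}<r_n$.

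Suppose that $\bar f\equiv1\bmod\mu\Theta$ has simple zeros and poles, and that its polar divisor $\Pi$ has large degree. Lift $\bar f-1$ to a section $f-1$ of $\mathcal O(\Pi-\mu\Theta)$. Then $\operatorname{div}f$ is an étale lift of $\operatorname{div}\bar f$, and $|f-1|<r_n$ on the boundary of $\mathcal U$. By Lemma 5, $\phi(\operatorname{div}\bar f)=0$.

Such functions generate all those congruent to $1$ modulo $\mu\Theta$. Indeed, by Chebotarev's theorem, each point off $\Theta$ is equivalent in the ray class group to a difference of two new points of arbitrarily large degree.

Finally, choose a second divisor $\Sigma'$ disjoint from $\Sigma$. By weak approximation, a function congruent to $1$ modulo $\mu H$ is a product of two functions congruent to $1$ modulo $\mu(H+\Sigma)$ and $\mu(H+\Sigma')$ respectively. ∎

## §4. Proof of the theorem over a $p$-adic field

For $m$ prime to $p$, the group $CH_0(X)/m$ is finite, by Saito–Sato [SS10] and Gabber's alterations (see [CT11]). It remains to treat the $p$-primary part of $A(T)$.

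By de Jong ([dJ97], Thm. 5.9), we may choose the Galois splitting field of $T$ so that it has a projective model $\mathcal V$ which is a $\Gamma$-pluri-nodal fibration over the integers of its field of constants $k_1$. This is a tower of semistable curves with marked sections and split nodes, each smooth outside the boundary of the previous one. The boundary is $\Gamma$-stable and contains the special fibre. Its complement $V^0$ is smooth, and we take $V\subset V^0$. By Lemma 1(i), we may replace $\Gamma$ by a Sylow subgroup. So *we assume that $\Gamma$ is a $p$-group.*

Let $z$ be a closed point of $\mathcal V$. Let $k_z/k_1$ be the unramified extension with the same residue field as $z$, and let $\pi_1$ be a uniformizer of $k_1$. Induction on the tower gives
$$R=\hat{\mathcal O}_{\mathcal V,z}\simeq O_{k_z}[[M]][[w_1,\dots,w_b]]/(m_0-\pi_1).$$
Here $M$ is a sharp toric monoid, $m_0\in M$, and $\bar M=M^{\rm gp}/\mathbf Zm_0$ is free. The elements of $R$ invertible off the boundary are the monomials times units ([Ka94], Thm. 11.6). Only finitely many pairs $(M,m_0)$ occur.

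For $D\subset\Gamma$, a *$D$-field* is a finite extension of $k$ with an action of $D$. Let $E$ be a faithful $D$-field, $F=E^D$, and $v\in V(E)$ an equivariant point, lying over $y\in U(F)$. For $s\in H^1(D,\hat S)^\vee=H^1(F,S_y)$, put
$$\psi(E,v,s)=\langle x\rangle\in A(T),\qquad x\in T_y(F),\quad\partial x=s.$$
These classes generate $A(T)$. By Proposition 2 and (2), *$\psi(E,v,s)$ does not change when $E$ is replaced by a larger $D$-field.*

**Lemma 7.** *Let $E_1$ be a $D$-field, $E_2/E_1$ a finite extension, $a\ge1$ and $c>1$. There is a faithful $D$-field $E_3\supset E_1$ such that:*

- *$E_3$ is linearly disjoint over $E_1$ from the maximal unramified extension $E_2^{\rm nr}$;*
- *$p^a$ divides $[E_3:E_1]$;*
- *$E_3$ contains an element $\theta$ with $\sum_{\sigma\in D}\sigma\theta=1$ and $|\theta|<c$.*

*Proof.* Put $F_1=E_1^D$. We may assume that $E_2$ is Galois over $F_1$ and contains $\mu_{4p}$. Let $F_2/F_1$ be totally ramified of large prime degree, and put $\Omega=E_2^{\rm nr}F_2$. The order of the kernel of $F_2^*/p\to\Omega^*/p$ is bounded independently of that degree. So some uniformizer $\pi$ of $F_2$ is not a $p$-th power in $\Omega$. Then $F_\infty=F_2(\pi^{1/p^\infty})$ is linearly disjoint from $E_2^{\rm nr}$ over $F_1$.

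By the theory of the field of norms [Wi83], the maximal pro-$p$ Galois group of $F_\infty$ is free of infinite rank. The image $\mathcal H$ in it of the absolute Galois group of $\Omega F_\infty$ has finite codimension in the Frattini quotient. So $\mathcal H$ contains arbitrarily many members of a basis. We can therefore lift the map onto $\operatorname{Gal}(E_1/F_1)$ to a map onto $D$ which sends $\mathcal H$ onto the kernel of $D\to\operatorname{Gal}(E_1/F_1)$.

This defines a $D$-extension $E_\infty/F_\infty$, linearly disjoint from $E_2^{\rm nr}$ over $E_1$. As $F_\infty$ is deeply ramified, the trace of $O_{E_\infty}$ contains the maximal ideal of $O_{F_\infty}$ [CG96]. This gives $\theta$. Take for $E_3$ a large enough finite $D$-stable subextension. ∎

Fix $z$, stable under $D$. For a reduced affinoid $k_z$-algebra $\Lambda$, with its spectral norm, let $\mathbf U(\Lambda)$ be the set of pairs $v=(a,w)$, where $a:M^{\rm gp}\to\Lambda^*$ is a homomorphism, $w\in\Lambda^b$, and
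$$a(m_0)=\pi_1,\qquad \|a(m)\|<1\ \ (m\in M\setminus0),\qquad\|w\|<1.$$
These are the $\Lambda$-points of $V^0$ which specialize to $z$. The *distance* between two of them is the maximum of $\|w-w'\|$ and of the $\|a(m)/a'(m)-1\|$, truncated at $1$.

Put $\operatorname{gr}\Lambda=\Lambda^*/(1+\Lambda^{\circ\circ})$. The *leading term* of $v$ is the induced map $M^{\rm gp}\to\operatorname{gr}\Lambda$. If $D$ acts on $\Lambda$ compatibly with $k_z$, it acts on $\mathbf U(\Lambda)$. Each $\sigma\in D$ sends a monomial to a monomial times a unit of $R$. So $D$ acts on leading terms, compatibly with its action on $\operatorname{Hom}(\bar M,\operatorname{gr}\Lambda)$. The *displacement* of $v$ is its greatest distance to a conjugate. It is less than $1$ exactly when the leading term is fixed.

The next lemma is the usual averaging argument of Tate and Sen.

**Lemma 8.** *Let $v\in\mathbf U(\Lambda)$ have displacement $r$. Let $\theta\in\Lambda$ satisfy $\sum\sigma\theta=1$ and $r\|\theta\|^2<1$. Then there is a fixed point with the same leading term as $v$. It agrees with $v$ in every equivariant quotient of $\Lambda$ in which $v$ is fixed.*

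*Proof.* On the open unit ball around $v$, take as coordinates $w'-w$ and $a'(m)/a(m)-1$, for $m$ in a basis of $\bar M$. Then $\sigma$ acts by
$$\xi\mapsto c_\sigma+A_\sigma\,\sigma(\xi)+O(\xi^2),$$
with integral coefficients and $\|c_\sigma\|\le r$. Hence $c_{\sigma\tau}=c_\sigma+A_\sigma\sigma(c_\tau)+O(r^2)$. It follows that $\xi=\sum_\tau\tau(\theta)c_\tau$ has displacement at most $r^2\|\theta\|^2$. Iterate. ∎

**Lemma 9.** *Let $E\supset k_z$ be a faithful $D$-field. If $v,v'\in\mathbf U(E)$ are fixed points lying in $V$, then $\psi(E,v,s)=\psi(E,v',s)$.*

*Proof.* We enlarge $E$ freely by Lemma 7. Let $Z$ be a smooth compactification of the $F$-variety $(V^0\otimes_{k_1}E)/D$, so that $v,v'\in Z(F)$. Over a dense open set containing $v$ and $v'$, the pull-back of $T$ is a constant $F$-torus. Choose an $F$-point $x$ of this torus with $\partial x=s$. The sections $x$ and $1$ give two rational maps $Z\dashrightarrow X$. The difference of the induced maps on $CH_0$ sends $[v]$ to $\psi(E,v,s)$ and kills traces from $E$. So it suffices to show that $[v]-[v']$ becomes a trace from $E$.

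We join $v=(a,w)$ to $v'=(a',w')$ by two paths. After enlarging $E$, we have $|a'/a|=|c|^\nu$, with $c\in F$, $|c|<1$ and $\nu\in\operatorname{Hom}(\bar M,\mathbf Z)^D$. The first path is
$$t\mapsto(a\,t^\nu,\ w),\qquad |c|\le|t|\le1.$$
It starts at $v$ for $t=1$, and ends at $t=c$ in a point with the same absolute values as $v'$.

The second path joins fixed points $(a,w)$ and $(a',w')$ with $|a|=|a'|$. The reduction of $a'/a$ is invariant and has order prime to $p$. So $a'/a=u\prod_\sigma\sigma(h)$, with $h,u\in\operatorname{Hom}(\bar M,O_E^*)$ and $u\equiv1$. Using coordinates in a basis of $\bar M$, take
$$t\mapsto\Bigl(a\,\bigl(1+t(u-1)\bigr)\prod_\sigma\sigma\bigl(1+t(h-1)\bigr),\ \ w+t(w'-w)\Bigr)$$
on the domain where $|t|\le1$ and all the $|1+t(\sigma h_i-1)|$ equal $1$. Its endpoints are $t=0$ and $t=1$.

In both cases the domain is defined over $F$, its complement in $\mathbf P^1_E$ is a finite union of open discs, and the leading term is fixed. Shrink those discs slightly. On the resulting larger affinoid $\mathcal U$, the path is still defined and has displacement less than $1$. Enlarge $E$ and apply Lemma 8. We get an $F$-analytic map $\gamma$ from $\mathcal U$ to an affine open subset of $Z$, and the endpoints that were already fixed are unchanged. It remains to show, for the endpoints $t_0,t_1$, that $[\gamma(t_0)]-[\gamma(t_1)]$ becomes a trace.

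Let $\mathcal B$ be the union of the closed discs corresponding to the complement of $\mathcal U$. It contains the boundary of $\mathcal U$, and $f=(t-t_0)/(t-t_1)$ is a unit on it. The class of $f$ in $\operatorname{gr}\mathcal O(\mathcal B_E)=\prod\operatorname{gr}E$ is invariant. This group has no $p$-torsion. After enlarging $E$, the class of $f$ has a $|D|$-th root, which is unique and hence invariant. Thus
$$f=N_{E/F}(g_1)(1+\varepsilon),\qquad\|\varepsilon\|<1.$$
Enlarge $E$ so that $\|\varepsilon\|\,|\theta|^2<1$. Then $N_{E/F}(1+\theta\varepsilon)=1+\varepsilon+O(\|\theta\varepsilon\|^2)$. Iterating, and approximating on $\mathcal B$ by rational functions, we find $g\in E(t)^*$ with $|f/N_{E/F}(g)-1|<r_n$ on $\mathcal B$. By Lemma 5, $[\gamma(t_0)]-[\gamma(t_1)]$ is a trace modulo $nCH_0(Z)$. Multiples of $n$ are traces too. ∎

*End of the proof.* The homomorphisms $\nu:M^{\rm gp}\to\mathbf R$ with $\nu(m_0)=1$ which are positive on $M\setminus0$ form a nonempty open convex set. Choose one with values in $\mathbf Z[1/p]$, and average it over $D$. We obtain an invariant $\nu$ with values in $p^{-j}\mathbf Z$, where $j$ is independent of $z$ and $D$. This has the following consequence.

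$(*)$ *Let $k_z\subset E'\subset E''$ be $D$-fields, with $E''$ faithful. Suppose that $p^j$ divides the ramification index of $E'/k_z$, and that $E''$ contains $\theta$ with $\sum\sigma\theta=1$ and $|\theta|^2|\pi_{E'}|<1$. Then $\mathbf U(E'')$ has a fixed point lying in $V$.*

Indeed, the leading terms over $E'$ with valuation $\nu$ form a $D$-set of cardinality prime to $p$, so one of them is fixed. A lift has displacement at most $|\pi_{E'}|$, and Lemma 8 applies. The fixed points are the rational points of an open subset of a smooth variety, so we can move the point into $V$.

For each $D$, apply Lemma 7 twice over $k_1$, once and for all, and tensor with $k_z$. By $(*)$, every $z$ stable under $D$ has a fixed point $(E_0,v_0)$ for which the ramification index of $E_0/k$ is bounded independently of $z$.

Now let $(E,v)$ be any equivariant point, specializing to $z$. Apply Lemma 7 twice over $k_z$. By $(*)$, we obtain a fixed point $(E_3,v_3)$ with $E_3$ linearly disjoint over $k_z$ from both $E$ and $E_0$. Then $E\otimes_{k_z}E_3$ and $E_0\otimes_{k_z}E_3$ are $D$-fields. Lemma 9 over these fields gives
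$$\psi(E,v,s)=\psi(E_3,v_3,s)=\psi(E_0,v_0,s).$$
So $A(T)\subset CH_0(X)/n$ lies in the subgroup generated by points of bounded ramification index. It is finite by Proposition 6. ∎

## §5. Proof of the theorem over a number field

Let $k$ be a number field. Enlarging $k$, we may assume $Y$ geometrically connected. Put $A=A(T)$ and, for each finite place $v$, $A_v=A_0(X_{k_v}/Y_{k_v})$. Each $A_v$ is finite by §4.

Moreover, *$A_v=0$ for almost all $v$.* At a place $v\nmid n$ of good reduction, $CH_0/n$ is the quotient $\pi_1^{\rm ab}/n$ of the special fibre ([SS10], [KS83]). We have $H^1(\bar X,\mathbf Z/n)=H^1(\bar Y,\mathbf Z/n)$, since $\varphi$ has a rational section and a geometrically rational generic fibre. By smooth and proper base change, $CH_0(X_{k_v})/n\to CH_0(Y_{k_v})/n$ is bijective for almost all $v$.

It remains to show that $A\to\prod_vA_v$ has finite kernel. We bound this kernel by restricting to curves.

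Let $C$ be a smooth projective curve mapping to $X$, with each component meeting $T$. Let $C^0$ be the inverse image of $T$, let $B=C\setminus C^0$, and let $q:P_C\to C^0$ be the induced torsor. Let $Q(C)$ be the quotient of $\operatorname{Pic}C$ by the images of zero-cycles of $P_C$. It is killed by $n$.

**Lemma 10.** *Suppose that $C$ is defined over a $p$-adic field, and let $\mathfrak b\subset C^0$ be a finite subscheme. Every unit on $\mathfrak b$ is the restriction of a function $h$, equal to $1$ on $B$, such that $\operatorname{div}h=q_*y$ for a zero-cycle $y$ on $P_C$ supported away from $\mathfrak b$.*

*Proof.* By (3), the fibre of $P_C$ at a point $c\in\mathfrak b$ has a point over every extension of degree $n$ of the residue field. The norms from these extensions generate the multiplicative group: use an unramified one and a totally ramified one.

Through each such point, choose a curve $C'$ mapping to $P_C$ and étale over $C$ at that point. The norm is then onto on the principal units of the completed local rings. On the completion of $C'$, choose a function with the required expansion at that point, and congruent to $1$ to high order at the other points above $\mathfrak b$ and at the points outside $P_C$. Take for $h$ a product of norms of such functions. ∎

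Now let $C$ be geometrically connected over $k$. Suppose given an étale map $W\to C$ such that:

- the inverse image of $B$ is $\operatorname{Spec}L$, where $L=\prod_{b\in B}L_b$ and each $L_b/k(b)$ is a Galois field extension;
- $P_C$ has a section over $W\setminus\operatorname{Spec}L$.

Modulo constants, the unramified Brauer group of the generic fibre of $P_C$ embeds in $H^2(\Gamma',\hat S)$ for a subgroup $\Gamma'\subset\Gamma$. So it has generators $\beta_1,\dots,\beta_s$, with $s$ independent of $C$.

**Proposition 11.** *The kernel of $Q(C)\to\prod_{v\text{ finite}}Q(C_{k_v})$ has order at most $n^s\prod_{b\in B}[L_b:k(b)]$.*

*Proof.* We follow Salberger's method [Sal88], in the form given by Harpaz and Wittenberg [HW16]. We use two known facts.

- There is a Hilbert set of closed points $c\in C$ at which the $\beta_i$ generate the unramified Brauer group of the fibre modulo constants ([HW16], Prop. 4.1, after Harari).
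- The Brauer–Manin obstruction is the only obstruction to the Hasse principle for torsors under tori ([Sa81], Cor. 8.7).

Add finitely many points to $B$, and components to $W$, so that the $\beta_i$ are defined on $P_C$ over the complement of $B$. Let $\chi_i\in H^1(L,\mathbf Q/\mathbf Z)$ be the residue of the pull-back of $\beta_i$ by the section.

*The obstructions.* Represent a class of the kernel by a divisor $z$ away from $B$. At every place $v$, write
$$z+\operatorname{div}f_v=q_*y_v,$$
with $y_v$ a local zero-cycle on $P_C$ away from $B$. This is possible at real places too, since a flasque real torus has trivial $H^1$. For almost all $v$, take $f_v=1$ and $y_v$ integral, using Lang's theorem.

The idèle $(f_v|_B)$ has a class in $\prod_b\operatorname{Gal}(L_b/k(b))^{\rm ab}$. By Lemma 10, we can make its components at the added points trivial without changing the others. So, on a subgroup of the kernel of index at most $\prod[L_b:k(b)]$, the product being over the original $B$, we can arrange that
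$$f_v|_B=\gamma\,N_{L/k(B)}(\lambda_v),$$
with $\gamma\in k(B)^*$ and $(\lambda_v)$ an idèle of $L$. Put
$$\omega_i=\sum_v\bigl(\operatorname{inv}_v\beta_i(y_v)-(\chi_i,\lambda_v)_v\bigr)\in\mathbf Q/\mathbf Z.$$
The $\omega_i$ are additive in all these data. We show that $z=0$ in $Q(C)$ when they all vanish. Our subgroup is then a subquotient of $(\mathbf Q/\mathbf Z)^s$ killed by $n$, which proves the proposition.

*Effective local cycles.* Fix a closed point $o$ of $P_C$ away from $B$. Choose a finite set of places $\Sigma$, containing the archimedean ones, outside which all the geometric data have good integral models, $z$, $o$ and $y_v$ are integral, $f_v=1$, and $\gamma$ and $\lambda_v$ are units. We may assume $\deg B\ge2$.

For $v\in\Sigma$, pass a smooth geometrically connected curve in $P_C$ through $y_v$ and $o$, dominating $C$. For $m$ large, Riemann–Roch on its completion moves $y_v+mo$ to an effective cycle with reduced image in $C$, by means of a function equal to $1$ at the points outside $P_C$. This does not change the values of the $\beta_i$. Multiplying $f_v$ by the norm of that function, we obtain a section $g_v$ of $\mathcal O(z+m\,q_*o)$ which defines this image and satisfies $g_v|_B=f_v|_B$.

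*A global section.* Choose $v_0\notin\Sigma$ which splits completely in $L$ and in the extensions defined by the $\chi_i$. Strong approximation off $v_0$ holds for the complement of a closed subset of codimension two in affine space ([HW16], Lemma 1.8). So there is $\lambda\in L^*$ close to $\lambda_v$ for $v\in\Sigma$, integral outside $\Sigma\cup\{v_0\}$, and such that at each remaining place at most one of its conjugates over $k$ reduces to zero.

Consider the affine space of sections $g$ with $g|_B=\gamma N(\lambda)$. For $m$ large it has integral points outside $\Sigma\cup\{v_0\}$. Its universal divisor is an affine space bundle over $C\setminus B$, so connected covers of $C$ remain connected over it. Apply Hilbert's theorem with strong approximation [Ek90]. We obtain $g$, close to the $g_v$ and integral outside $\Sigma\cup\{v_0\}$, whose divisor is a closed point $c$ in our Hilbert set.

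*Local points of the fibre at $c$.* Above $\Sigma$, take points close to the effective cycles just constructed. At the other places, a local component of $c$ which does not meet $B$ modulo that place lifts to an integral point, where the $\beta_i$ vanish. Above $v_0$, the remaining components lift through $W$, again with zero invariants.

Elsewhere, $c$ meets $B$ only below a prime $\mathfrak q$ of $L$ dividing $\lambda$. Such a prime has degree one over $k$, and the intersection multiplicity is $\operatorname{ord}_{\mathfrak q}\lambda$. These components lift through $W$. By the usual residue formula they contribute
$$\operatorname{ord}_{\mathfrak q}(\lambda)\,\chi_i(\mathrm{Frob}_{\mathfrak q})=(\chi_i,\lambda)_{\mathfrak q}.$$
By reciprocity for $(\chi_i,\lambda)$ and for $\beta_i(o)$, the sum of all the invariants of $\beta_i$ is $\omega_i=0$. So the fibre at $c$ has a rational point, and $z\sim c-m\,q_*o$ vanishes in $Q(C)$. ∎

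Put $X'=X\times\mathbf P^3$ and $T'=T\times\mathbf P^3$. For a curve $C\subset X'$, (1) gives a map $Q(C)\to A$.

**Lemma 12.** *Let $\alpha_1,\dots,\alpha_r\in A$ vanish in every $A_v$. There is a smooth geometrically connected curve $C\subset X'$ such that:*

*(i) $B$ consists of one closed point on each divisorial component of $X'\setminus T'$, lying in a prescribed dense open subset of that component;*

*(ii) each $\alpha_i$ comes from the kernel of $Q(C)\to\prod_vQ(C_{k_v})$.*

*Proof.* *Step 1.* We represent each $\alpha_i$ by a cycle $\tilde z_i$ on $T'$ with the following property: over each $k_v$, it is a neutral cycle plus the divisor of a function on a smooth, possibly disconnected, curve in $X'_{k_v}$.

Start with a representative $z$ on $T$. It is neutral at all places outside a finite set $\Sigma$. For $v\in\Sigma$, it is a neutral cycle plus the image of $\operatorname{div}f_v$, where $f_v$ is a function on a smooth projective curve $C_v$ mapping to $X_{k_v}$. By the moving lemma for rational equivalences ([Le98], Part I, II.3.5.14), we may assume that all components of $C_v$ meet $T$ and that $\operatorname{div}f_v$ lies over $T$. By specialization, we may assume these data defined over a number field $k'_v\subset k_v$.

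Embed $C_v$ in $X'$ by means of an embedding in $\mathbf P^3$. Let $\delta_v$ be the direct image of $\operatorname{div}f_v$ from $X'_{k'_v}$ to $X'$. Translate each embedding by a general $k$-point of $R_{k'_v/k}PGL_4$. Then $C_v$ avoids the other conjugates of $\operatorname{div}f_v$, and all the $\delta_{v'}$ with $v'\ne v$. For a general $t\in\mathbf P^3(k)$, put
$$\tilde z=\sum_v\delta_v+\Bigl(z-\mathrm{pr}_*\sum_v\delta_v\Bigr)\times t.$$
Then $\mathrm{pr}_*\tilde z=z$. Over $k_v$, the cycle $\tilde z-\operatorname{div}f_v$ is supported off $C_v$ and has neutral projection. This also holds for $v\notin\Sigma$, with $C_v$ empty. After subtracting a neutral cycle, it has degree zero on each fibre $\mathbf P^3$. In each fibre concerned, choose a smooth rational curve through its support and avoiding $C_v$. Adding these curves to $C_v$ gives the required property.

At almost all places $\tilde z$ is neutral and no curve is needed. Translating by general elements of $PGL_4(k)$, we make the data for the different $\alpha_i$ disjoint. So at each of finitely many places $v$, we have one smooth curve $C_v\subset X'_{k_v}$ which carries all the relations needed there.

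*Step 2.* Let $\mathbf B$ be the affine space of $(\dim X'-1)$-tuples of forms of a fixed large degree which vanish on the supports of the $\tilde z_i$. For each of these places, choose $b_v\in\mathbf B(k_v)$ defining a curve $C_v\cup C'_v$, where $\mathfrak b=C_v\cap C'_v$ is finite, lies in $T'$, and avoids the cycles in the relations.

By Lemma 10, we can modify each function on $C_v$ so that it equals $1$ on $\mathfrak b$. This only changes the neutral part of its divisor. Extend the function by $1$ to $C'_v$. Each relation then says that $\tilde z_i-q_*y_i$ is a principal Cartier divisor on $C_v\cup C'_v$, supported in the smooth locus.

Over the henselization of $\mathbf B_{k_v}$ at $b_v$, the cycle $y_i$ deforms, by smoothness. The resulting line bundle on the universal curve is trivial on the closed fibre. It is therefore an $n$-th power, by the Kummer sequence and proper base change. So, for $b$ close enough to $b_v$ with $C_b$ smooth, each $\tilde z_i$ vanishes in $Q(C_b)$.

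The general member of $\mathbf B$ is smooth and geometrically connected. Over each boundary divisor, the incidence variety is a vector bundle, hence irreducible. Hilbert's theorem with weak approximation gives $b\in\mathbf B(k)$ which is close to all the $b_v$ and satisfies (i). ∎

*End of the proof.* A torsor under a torus is trivial over a strictly henselian discretely valued field of residue characteristic zero. So the generic point of each boundary divisor of $X'$ has an étale neighbourhood over which $P$ has a section away from the boundary. Fix these neighbourhoods, and use their images as the open sets in Lemma 12(i).

For the curve so obtained, the number of points of $B$ and the degrees $[L_b:k(b)]$ are bounded independently of the $\alpha_i$. By Proposition 11, the finitely generated subgroups of $\ker(A\to\prod_vA_v)$ have bounded order. So this kernel is finite, and so is $A$. ∎

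## §6. Zero-cycles on rationally connected fibrations

Since the base is arbitrary, the theorem can be iterated, and it extends to some homogeneous spaces.

**Corollary 13.** *Let $k$ be a number field or a $p$-adic field. Let $X=X_r\to\dots\to X_0=Y$ be dominant morphisms of smooth, projective, connected $k$-varieties. Suppose that each generic fibre is stably birational either to a connected linear group, or to $GL_N/H$ with $H$ connected reductive or of multiplicative type. Then $A_0(X/Y)$ is finite.*

*Proof.* We may assume $r=1$. If $H$ is of multiplicative type, embed it in a quasi-trivial torus $R$. Then $GL_N/H$ is stably birational to the torus $R/H$.

Let $H$ be connected reductive. Over a $p$-adic field or a number field, every $H$-torsor reduces to some maximal torus ([Ko86], Lemma 10.2; [Bo98], Thm. 5.10). Let $T$ be the tautological torus over the scheme of maximal tori of $H$. Then every closed point of the family $GL_N/H$ lifts, with the same residue field, to the family $GL_N/T$. The map between these families respects the base sections. So the finite kernel attached to $GL_N/T$ surjects onto $A_0(X/Y)$. ∎

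In particular, over a number field, $CH_0(X)$ is finitely generated for every such tower over a curve of any genus.

We end by recalling earlier results. Over $p$-adic fields, the prime-to-$p$ statement of [CT05] was extended to all smooth projective varieties, modulo a divisible group, by Saito and Sato [SS10]. Merkurjev [Me08] computed $A_0$ for tori of dimension at most three over any field.

Over number fields, $A_0(X)$ is finite for geometrically rational surfaces [CT83]. Finiteness theorems for $A_0(X/Y)$, with $Y$ a curve, were obtained for conic bundles [Gr87], for certain quadric fibrations ([CTSk93], [PaSu95]) and for Severi–Brauer fibrations of squarefree index [Fr98]. Those proofs rest on the theorem of Merkurjev and Suslin. The fibration method [HW16] describes the image of $CH_0$ in the product of the local Chow groups. It bounds a kernel here because (1) presents that kernel as a cokernel.

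One expects $A_0(X/Y)$ to be finite, over both kinds of fields, whenever the generic fibre is rationally connected. We do not prove this. Our argument uses the group law in §2 and the unit section in (1), and it does not cover torsors without a rational section.
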